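\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\rar}{\longrightarrow}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Co}[Th]{Corollary}
\numberwithin{equation}{section}

\title[Homological stability beyond slope one]{Homological stability beyond slope one\\ for finite classical groups}
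\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integral homology of the general linear, symplectic, unitary and orthogonal groups over a finite field with at least five elements stabilizes with slope strictly greater than 1, and that the slope can be taken arbitrarily close to 2 for all but finitely many such fields. Over $\F_p$ with $p$ odd, our slope is $2(p-1)/(p+1)$. We prove that it is optimal for the general linear and symplectic groups by constructing infinite families of unstable classes.
\end{abstract}

\maketitle

\section{Introduction}

Over a field other than $\F_2$, the classical groups satisfy homological stability with slope 1. This is due to Quillen for the general linear groups, and to Sprehn and Wahl \cite{SW} for the symplectic, unitary and orthogonal groups. We improve the slope for all four families over every finite field with at least five elements. For a field $\F$ with $p^r>2$ elements, set
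\[ c=c(\F)=\frac{2\tau}{\tau+2},\qquad \tau=\min\{r(p-1),\,2p\}. \]

\begin{Th}\label{A}
Let $\F\neq\F_2$ be a finite field, with a nontrivial involution in the unitary case. The maps
\begin{align*}
H_d(\GL_n(\F);\Z)&\rar H_d(\GL_{n+1}(\F);\Z)\\
H_d(\Sp_{2n}(\F);\Z)&\rar H_d(\Sp_{2n+2}(\F);\Z)\\
H_d(\UU_{n,n}(\F);\Z)&\rar H_d(\UU_{n+1,n+1}(\F);\Z)\\
H_d(\OO_{n,n}(\F);\Z)&\rar H_d(\OO_{n+1,n+1}(\F);\Z)
\end{align*}
are onto for $d\le cn$ and bijective for $d\le cn-1$.
\end{Th}

The first values of $c$ are
\[
\begin{array}{c|ccccccccc}
|\F|&3&4&5&7&8&9&11&13&16\\ \hline
c&1&1&4/3&3/2&6/5&4/3&5/3&12/7&4/3
\end{array}
\]

The main theorem of \cite{SW} is the same statement with $c=1$, and to our knowledge no larger slope was known for any finite field. For $\GL_n$ with $\F_p$ coefficients, Galatius--Kupers--Randal-Williams \cite{GKRW} obtain surjectivity for $d\le n+r(p-1)-2$, a slope 1 range that can be better than ours for small $n$. Schlichting \cite{Sch} proves slope 2 for symplectic groups over local rings, but needs an infinite residue field. The theorem of Sierra--Wahl \cite{SiW} for more general rings has slope $\frac23$. Theorem~\ref{main} below gives slightly better ranges at the characteristic than Theorem~\ref{A}.

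\subsection{Optimality}

Over odd prime fields, the slope of Theorem~\ref{A} is the true one for the first two families.

\begin{Th}\label{B}
Let $p$ be an odd prime, $s\ge1$ and $N=(p+1)s$. Then
\begin{align*}
H_{2(p-1)s}(\GL_N(\F_p),\GL_{N-1}(\F_p);\F_p)&\ne0,\\
H_{(p-1)s}(\Sp_N(\F_p),\Sp_{N-2}(\F_p);\F_p)&\neq0.
\end{align*}
Hence the optimal stability slope for $\GL_n(\F_p)$ and $\Sp_{2n}(\F_p)$, with $\Z$ or $\F_p$ coefficients, is $2(p-1)/(p+1)$.
\end{Th}

In particular, slope 1 cannot be improved for these groups over $\F_3$. Wang \cite{Wang} recently showed that the optimal slope for $\GL_n(\F_2)$ is $\frac23$, which is the value of the same formula at $p=2$, and left the other finite fields open. The classes of Lahtinen--Sprehn \cite{LS} gave the upper bound $2(p-1)/p$ for $\GL_n(\F_p)$.

The slope $c$ tends to 2 with $p$. We also obtain a range whose slope tends to 2 with $r$.

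\begin{Th}\label{C}
If $\F\neq\F_2$ has $p^r$ elements, the relative integral homology of each of the four inclusions in Theorem~\ref{A} vanishes in degrees $d\le\frac{r}{r+10}(2n-r)$.
\end{Th}

So any given slope below 2 holds for all but finitely many finite fields. No slope above 2 is possible for $\GL_n$, by Quillen's computation at the primes dividing $|\F|-1$ \cite{Qui}.

\begin{rem}
We do not determine the optimal slope for $r>1$, or for the orthogonal and unitary groups, and we get no better slope over $\F_4$. The infinite fields and degenerate forms allowed in \cite{SW} are not treated here.
\end{rem}

\subsection{Vanishing ranges}

The stable homology of the general linear and symplectic groups is trivial at the characteristic \cite{Qui}, \cite[Thm III.4.6]{FP}. This gives:

\begin{Co}\label{D}
For $q=p^r>2$,
\[ H_d(\GL_n(\F_q);\F_p)=H_d(\Sp_{2n}(\F_q);\F_p)=0\quad\text{for }0<d<c(n+1)-1. \]
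For $q=p\ge5$ the bound is attained infinitely often: for all $s\geq 1$,
\[ H_{2(p-1)s-1}(\GL_{(p+1)s-1}(\F_p);\F_p)\neq0,\quad H_{(p-1)s-1}(\Sp_{(p+1)s-2}(\F_p);\F_p)\ne0. \]
\end{Co}

For $s=1$, this non-vanishing is due to Sprehn \cite{Spr} and Bendel--Nakano--Pillen \cite{BNP1} respectively.

\subsection{Algebraic groups and Schubert cells}

The proof does not use buildings. Following Bendel--Nakano--Pillen \cite{BNP1}, we filter the cohomology of the finite group by rational cohomology groups of the ambient algebraic group, one for each dominant weight. We compare these groups in consecutive ranks, one Schubert cell at a time, using the Grothendieck--Cousin filtration studied by Kempf \cite{Kem}. Each cell leaves a block of coordinates free, on which a smaller classical group acts with polynomial coefficients. Invariant theory gives a slope 2 range for that block, and a weight count shows that each remaining coordinate forces a definite amount of cohomological degree. The slope $c$ balances the two estimates.

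\medskip\noindent
{\em Organization of the paper:} Section~\ref{sec:alg} passes to algebraic groups, and Section~\ref{sec:poly} treats polynomial coefficients. Section~\ref{sec:cells} contains the decomposition into cells and the weight count. Theorems~\ref{A} and~\ref{C} are proved in Section~\ref{sec:stab}, and Theorem~\ref{B} and Corollary~\ref{D} in Section~\ref{sec:opt}. The appendix proves an elementary inequality.

\section{Finite groups and algebraic groups}\label{sec:alg}

In this section we fix notation and show that the filtration of \cite{BNP1} is compatible with stabilization. Our reference for rational representations is \cite{Jan}.

Let $k=\overline{\F}_p$ and $q=p^r$. Let $G_m$ be $\GL_m$, $\Sp_{2m}$ or $\SO_{2m}$ over $k$ (types A, C, D), with natural module $V$ and Weyl group $W$. Here $\SO$ is the identity component of $\OO$, also when $p=2$. Weights are vectors in $\Z^m$. We write $\|\la\|=\sum|\la_i|$, and $\ell(\la)$ for the number of nonzero coordinates. The positive roots are $e_i-e_j$ for $i<j$, together with $e_i+e_j$ in types C and D, and $2e_i$ in type C. A root has two {\em ends}, at $i$ and $j$; both ends of $2e_i$ are at $i$.

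Let $B=TU$ be the negative Borel subgroup. We write $\nabla(\xi)$ and $\Delta(\xi)$ for the induced and Weyl modules with extremal weights $W\xi$, and $M^{(j)}$ for Frobenius twists. Restriction from $G_m$, or from a parabolic subgroup, to a Borel subgroup is an isomorphism in cohomology, and $H^*(G_m,\nabla(\mu)\otimes M)=H^*(B,\mu\otimes M)$ for $\mu$ dominant \cite[II.4.5--4.7]{Jan}.

The Hochschild complex of a unipotent or infinitesimal group scheme $K$ is filtered by powers of the augmentation ideal. In all our cases, $\operatorname{gr}K$ is the product of a vector group $\mathfrak a$ and the $r$th Frobenius kernel of a vector group $\mathfrak b$. The graded complex then has cohomology
\begin{equation}\label{may}
\bigotimes_{j\ge0}\Lambda(\mathfrak a^{*(j)})\otimes\bigotimes_{j\ge1}S(\mathfrak a^{*(j)})\otimes\bigotimes_{0\le j<r}\Lambda(\mathfrak b^{*(j)})\otimes\bigotimes_{1\le j\le r}S(\mathfrak b^{*(j)}),
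\end{equation}
with exterior generators in degree 1 and symmetric generators in degree 2 \cite[I.4.27, I.9.13--14]{Jan}. For $p=2$ this holds after the further natural filtration of a symmetric algebra by powers of the ideal of squares.

\subsection{Pairs of modules}

Embed $G_n$ in $G_{n+1}$ by omitting one coordinate $a$. We take $a=n+1$ in types C and D. In type A all choices are conjugate, and we will use several.

A {\em pair} $M$ is a $G_n$-map $M_{n+1}\to M_n$ from a $G_{n+1}$-module to a $G_n$-module. Its relative cohomology is the cohomology of the fiber of restriction, so there is an exact sequence
\[ H^{d-1}(G_n,M_n)\to\HH^d(M)\to H^d(G_{n+1},M_{n+1})\to H^d(G_n,M_n). \]
We say that a pair, or a complex of pairs, is {\em built from} others if it is obtained from them by extensions and increasing unions. Vanishing of $\HH^d$ is inherited under these operations.

Suppose that $\la\in\Z^{n+1}$ is dominant with a zero coordinate, and let $\la'$ be obtained by deleting a zero. Restriction of sections to the smaller flag variety gives nonzero maps $\nabla(\pm\la)\to\nabla(\pm\la')$, and we denote these pairs by $\nabla(\pm\la)$. Such a map is unique up to a scalar, since it is determined by its effect on the weight space $\pm\la'$, which is a line in both modules.

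Fix either the $\ell^1$ or the $\ell^\infty$ norm, and define the {\em height} of a weight $\la$ to be its norm followed by $\ip\la\la$, ordered lexicographically. Every module is filtered by its largest submodules whose weights have at most a given height. Deleting a coordinate does not increase the height, so this also filters pairs.

\begin{lem}\label{filt}
The pair of bimodules $k[G]=(k[G_{n+1}]\to k[G_n])$ is built, in order of height, from one copy of each of the following, with $\la$ dominant:
\begin{enumerate}
\item $\nabla(\la)\boxtimes\nabla(-\la)$, for $\la\in\Z^{n+1}$ with a zero coordinate;
\item $(\nabla(\la)\boxtimes\nabla(-\la)\to0)$, for $\la\in\Z^{n+1}$ with no zero coordinate;
\item in type D, $(0\to\nabla(\la)\boxtimes\nabla(-\la))$, for $\la\in\Z^n$ with $\la_n<0$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter by height for the left action. By the theorem of Donkin and Koppinen \cite[II.4.20]{Jan}, the graded piece of $k[G_m]$ of a given height is the sum of the $\nabla(\la)\boxtimes\nabla(-\la)$ of that height. Non-extremal weights have smaller height, and deleting a nonzero coordinate lowers the height. So the component from $\la\in\Z^{n+1}$ to $\kappa\in\Z^n$ vanishes unless $\kappa$, extended by zero, lies in $W\la$.

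The component from $\la$ to $\la'$ is nonzero. Indeed, a diagonal matrix coefficient of an extremal weight vector restricts on the torus of $G_n$ to the character $\la'$, whereas functions of lower filtration restrict to sums of characters of smaller height. The only summands of the target not of the form $\la'$ are those in (3).
\end{proof}

Let $F$ be a Steinberg endomorphism of a connected reductive group $G$. The Lang map identifies $G/G^F$ with $G$, so Shapiro's lemma gives
\begin{equation}\label{lang}
H^*(G^F;k)\cong H^*(G,k[G]),
\end{equation}
naturally in $(G,F)$, where $G$ acts on itself by $x\mapsto gxF(g)^{-1}$ (compare \cite[Sec 2]{BNP1}). For $\mu,\la$ dominant, put
\[ E(\mu,\la)=\nabla(\mu)\otimes\nabla(-\la)^{(r)}. \]
For $G_m(\F_q)$, the pieces in Lemma~\ref{filt} become the modules $E(\la,\la)$. For the unitary group $\UU_m(q)\subset\GL_m(\F_{q^2})$ they become $E(\la,\la^*)$, where $\la^*$ is the dominant weight in $-W\la$.

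\section{Polynomial coefficients}\label{sec:poly}

We now prove a stability range for the algebraic groups $G_n$. A strict polynomial functor $Y$ has {\em width at most $e$} if every weight of every $Y(k^N)$ has at most $e$ nonzero coordinates. Widths add under tensor products and are unchanged by Frobenius twists. For two such functors, $Y_1(V)^*\otimes Y_2(V)$ is a pair, by means of the inclusion and the projection between the natural modules. Set
\[ \delta=2\ \text{ in types A and C},\qquad \delta=1\ \text{ in type D}. \]

\begin{prop}\label{poly}
If the widths of $Y_1$ and $Y_2$ add up to at most $e$, then $\HH^d(Y_1(V)^*\otimes Y_2(V))=0$ for $d+e<2n+\delta$.
\end{prop}

Stabilization for such coefficients, and its relation to $\Ext$ groups of polynomial functors, are due to Touz\'e \cite{Tou}. His bound depends on the degree of the functor, whereas we need one that does not see Frobenius twists. We start with two lemmas.

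\begin{lem}\label{rows}
Let $M$ be a $\GL_N$-module all of whose weights have at least $h$ positive coordinates. Then $H^i(\GL_N,M)=0$ for $i<h$, and $H^i(\GL_N,M\otimes S^b(V^*)^{(1)})=0$ for $i<h-1$ and all $b$.
\end{lem}

\begin{proof}
By \eqref{may}, a weight of $H^i(U,M)$ is a weight of $M$ plus multiples of at most $i$ roots, each of which lowers only one coordinate. So $H^i(B,M)=0$ for $i<h$; this uses only the $B$-module structure.

Let $M_j^{(1)}$ be the $j$th cohomology of the first Frobenius kernel of $\GL_N$ with coefficients in $M$. For the same reason, the weights of $M_j$ have at least $h-j$ positive coordinates. Hence
\[ H^i(\GL_N,M_j\otimes S^b(V^*))=H^i(B,M_j\otimes(-be_N))=0\quad\text{for }i<h-j-1, \]
and the Hochschild--Serre spectral sequence gives the second claim.
\end{proof}

For $N<N'$, {\em truncation} sends a polynomial $\GL_{N'}$-module to the sum of its weight spaces supported on the first $N$ coordinates. It is exact and sends $Y(k^{N'})$ to $Y(k^N)$. It sends $\nabla(\kappa)$ to $\nabla(\kappa)$ if $\ell(\kappa)\le N$, and to zero otherwise.

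\begin{lem}\label{trunc}
Let $Y$ have width at most $e$, and let $\kappa$ be a partition with $\ell(\kappa)\le N'$.
\begin{enumerate}
\item $\Ext^i_{\GL_{N'}}(Y,\nabla(\kappa))=0=\Ext^i_{\GL_{N'}}(\Delta(\kappa),Y)$ for $i+e<\ell(\kappa)$.
\item If $\ell(\kappa)\le N$, truncation induces an isomorphism from $\Ext^*_{\GL_{N'}}(Y,\nabla(\kappa))$ to $\Ext^*_{\GL_N}(Y,\nabla(\kappa))$.
\end{enumerate}
\end{lem}

\begin{proof}
The weights of $Y^*\otimes\nabla(\kappa)$ have at least $\ell(\kappa)-e$ positive coordinates. So (1) follows from Lemma~\ref{rows} and transpose duality.

For (2), induce $\nabla(\kappa)$ from the parabolic containing $B$ with Levi factor $\GL_N\times\GL_{N'-N}$. The center of the second factor has weights $\le0$ on $Y^*$, and weights $<0$ on the higher cohomology of the unipotent radical. Only $Y(k^N)^*$ and the degree zero cohomology of the radical can therefore contribute.
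\end{proof}

\begin{proof}[Proof of Proposition~\ref{poly}]
We may assume that the functors are homogeneous.

{\em Type A.} Let $w_1,w_2$ be the two widths. Polynomial $\GL_{n+1}$-modules of a fixed degree form a highest weight category. In its derived category, $Y_2$ is an iterated extension of objects $\nabla(\kappa)[-j]$, each occurring $\dim\Ext^j(\Delta(\kappa),Y_2)$ times. Truncation turns this into a statement about pairs. By Lemma~\ref{trunc}(2), the terms with $\ell(\kappa)\le n$ contribute nothing to $\HH^d$. The others contribute $\Ext^{d-j}_{\GL_{n+1}}(Y_1,\nabla(\kappa))$. By Lemma~\ref{trunc}(1), a nonzero contribution needs $j\ge n+1-w_2$ and $d-j\ge n+1-w_1$.

In the other types $V\cong V^*$, so we may take the pair to be $Y(V)^*$ with $Y$ of width at most $e$.

{\em Type C.} We have $H^*(\Sp_N,Y^*)=\Ext^*_{\GL_N}(Y,k[\GL_N/\Sp_N])$, and the coordinate ring is $S(\Lambda^2V)$ with the Pfaffian inverted. By \cite{Bof}, $S(\Lambda^2V)$ has a good filtration, with one factor $\nabla(\kappa)$ for each partition whose columns have even length. Inverting the Pfaffian only adds factors with $\kappa_N<0$, and there is no $\Ext$ from a polynomial module to these \cite[II.6.20]{Jan}. So we may use $S(\Lambda^2V)$ itself. In the degree of $Y$, restriction from $N=2n+2$ to $N=2n$ is then truncation. By Lemma~\ref{trunc}(2), the relative cohomology is built from the groups
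\begin{equation}\label{spterms}
\Ext^*_{\GL_{2n+2}}(Y,\nabla(\kappa)),\qquad \kappa\text{ with even columns},\quad \ell(\kappa)=2n+2.
\end{equation}
Now apply Lemma~\ref{trunc}(1).

{\em Type D.} The case $n=0$ is trivial, so let $n\ge1$. For $p$ odd,
\[ H^*(\SO_N,Y^*)=H^*(\OO_N,Y^*)\oplus H^*(\OO_N,Y^*\otimes\det). \]
The ring $k[\GL_N/\OO_N]$ is $S(S^2V)$ with the discriminant inverted, and $S(S^2V)$ has a good filtration indexed by the partitions with even parts \cite{Bof}. The first summand is treated as in type C, now with $\ell(\kappa)\ge2n+1$. In the second summand only partitions with $N$ odd parts contribute, so it vanishes for $d+e<N$. Both relative groups thus vanish for $d+e<2n+1$.

For $p=2$, the quotient $\Sp_N/\OO_N$ is the affine space of quadratic forms with a given polarization. Its coordinate ring is filtered by degree with quotients $S^b(V^*)^{(1)}$, compatibly with stabilization. So the relative cohomology for $\OO$ is built from the groups \eqref{spterms} with $Y^*$ replaced by $Y^*\otimes S^b(V^*)^{(1)}$. These vanish for $d+e<2n+1$ by Lemma~\ref{rows}. The same range holds for $\SO$, because $\ind_{\SO}^{\OO}k$ is an extension of $k$ by $k$.
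\end{proof}

\section{Schubert cells and configurations}\label{sec:cells}

In this section we show that a nonzero class in $\HH^d(E(\mu,\la))$ gives a solution of a system of equations between weights. We then bound the degree of such solutions from below.

Fix a dominant weight $\mu$ of $G_m$. For a weight $\xi$, let $R(\xi)$ be the set of positive roots $\al$ with $\ip\xi\al<0$. Call such a root {\em crossing} if $\al_i\xi_i<0$ at both of its ends. Let $I(\xi)$ be the set of those $i$ with $\mu_i=\xi_i=0$ that are not an end of any root in $R(\xi)$.

Explicitly, in type A the set $I(\xi)$ is the interval of positions lying after all positive entries and before all negative entries of $\mu$ and $\xi$. In types C and D it is empty if $\xi$ has a negative entry, and otherwise consists of the positions after all nonzero entries of $\mu$ and $\xi$.

\begin{Def}
Let $I$ be either $\emptyset$ or $I(\xi)$. To each positive root $\al$ with at most one end in $I$, attach {\em generators} $x_{\al,j}$ ($j\ge0$) of degree 1 and $y_{\al,j}$ ($j\ge1$) of degree 2. The $x_{\al,j}$ with $j<r$ and the $y_{\al,j}$ with $j\le r$ are {\em low}. The others are {\em high}, and are allowed only if $\ip\xi\al\le0$.

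A {\em configuration} for $(\mu,\xi,I)$ is a finite multiset of allowed generators, together with integers $n_\al\ge1$ for $\al\in R(\xi)$, such that
\begin{equation}\label{nu}
\nu=\xi-\sum_{\al\in R(\xi)}n_\al\al-\sum_{\text{high}}p^{j-r}\al
\end{equation}
satisfies
\begin{equation}\label{balance}
\mu_i+\sum_{\text{low}}p^j\al_i=q\nu_i\qquad\text{for all }i\notin I.
\end{equation}
Its {\em degree} $D$ is $|R(\xi)|$ plus the sum of the degrees of its generators. Its {\em width} $e$ is the number of its generators with an end in $I$.
\end{Def}

\subsection{From cohomology classes to configurations}

\begin{prop}\label{cousin}
Let $\mu$ and $\la$ be dominant.

\noindent(1) If $H^d(G_m,E(\mu,\la))\ne0$, there is a configuration of degree $d$ for $(\mu,\xi,\emptyset)$, for some $\xi\in W\la$.

\noindent(2) If $\mu,\la\in\Z^{n+1}$ each have a zero coordinate and $\HH^d(E(\mu,\la))\neq0$, there is a configuration of one of the following kinds:
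\begin{itemize}
\item[(a)] for $(\mu,\xi,I(\xi))$ with $\xi\in W\la$ and $|I(\xi)|=z+1\ge1$, such that
\[ d\ge D+\max\{0,\,2z+\delta-e\}; \]
\item[(b)] for $(\mu,\xi,\emptyset)$ with $\xi\in W\la$ and $I(\xi)=\emptyset$, such that $d=D$;
\item[(c)] in rank $n$, for $(\mu',\xi',\emptyset)$ with $\xi'\in W\la'$ and $I(\xi')=\emptyset$, such that $d=D+1$. If $\la=\mu$ and the type is A or C, then $R(\xi')$ contains a crossing root.
\end{itemize}
\end{prop}

\begin{proof}
Let $P_\xi$ be the parabolic subgroup with roots $\{\al:\ip\xi\al\ge0\}$. The variety $X=G/P_\la$ has $T$-fixed points $x_\xi$ for $\xi\in W\la$, with stabilizers $P_\xi$. Let $\mathcal L$ be the line bundle with weight $-\xi$ at $x_\xi$. By Kempf vanishing,
\[ H^*(G,E(\mu,\la))=H^*(B,\mu\otimes R\Gamma(X,\mathcal L)^{(r)}). \]

{\em Step 1: a single cell.} Filtering $X$ by closed $B$-stable subsets builds $R\Gamma(X,\mathcal L)$ from the local cohomology along the cells $Bx_\xi$. Each cell is an affine space, and its normal space $\mathcal N$ at $x_\xi$ has weights $R(\xi)$. The local cohomology is concentrated in degree $|R(\xi)|$. Filtered by order of pole, it has as quotients the sections of the bundles with fiber $\mathcal L\otimes\det\mathcal N\otimes (S^b\mathcal N^*)^*$. So it is built from the modules
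\[ \ind_{B\cap P_\xi}^B\chi,\qquad \chi=-\xi+\sum_{\al\in R(\xi)}n_\al\al,\quad n_\al\ge1. \]
Let $K\subset U$ be the preimage of $U\cap P_\xi$ under the $r$th Frobenius map. The $r$th twist of this module is $\ind_{TK}^B(q\chi)$. As $B/TK$ is affine, it contributes
\begin{equation}\label{cell}
H^{*-|R(\xi)|}(TK,\mu+q\chi).
\end{equation}
For this $K$, the generators of \eqref{may} are exactly the allowed generators for $I=\emptyset$, with weights $p^j\al$. The condition that a monomial contribute to the $T$-invariants is \eqref{balance}. This proves (1).

{\em Step 2: comparing the two ranks.} Choose the omitted coordinate $a$ with $\mu_a=0$. The map in the pair $E(\mu,\la)$ is induced by $B_n=B_{n+1}\cap G_n$ and $X_n\subset X_{n+1}$. The cell of $\xi$ meets $X_n$ only if $x_\xi\in X_n$. In that case $\xi_a=0$, and the intersection is the cell of the weight $\xi'$ obtained by deleting $\xi_a$. So the relative cohomology is built from one relative term for each cell of $X_{n+1}$. We want each cell to satisfy
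\begin{equation}\label{dich}
a\in I(\xi)\quad\text{or}\quad I(\xi)=\emptyset.
\end{equation}
This is automatic in types C and D.

In type A, first let $a$ be the last zero of $\mu$. Let $S(\xi)$ be the last position at which $\xi$ or $\mu$ is positive, or 0 if there is none. Let $X^S$ be the union of the cells with $S(\xi)=S$. A point of $X_{n+1}$ determines a subspace $A\subset V$, equal to $\langle e_i:\xi_i>0\rangle$ at $x_\xi$. For $S\ge S(\mu)$, the union of the strata up to $X^S$ is the open set where $A\cap\langle e_i:i>S\rangle=0$. We may therefore treat the local cohomology along each $X^S$ separately.

If $S\ge a$, all cells of $X^S$ have $I(\xi)=\emptyset$. If $S<a$, the open sets defining $X^S$ are stable under the parabolic $Q\supset B_{n+1}$ with Levi block $\{S+1,\dots,a\}$, and $\mu$ is a character of $Q$. So we may replace $B_{n+1}$ by any Borel subgroup of $Q$ that contains $B_n$. Take the one for which the coordinate $a$ is moved directly after $S$, and renumber so that $a=S+1$. This changes neither $\mu$ nor the description of $X^S$, and now its cells satisfy \eqref{dich}.

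{\em Step 3: cells with $I(\xi)=\emptyset$.} Apply Step 1 in each rank separately. This gives (b) or (c), as $I(\xi')=I(\xi)\setminus\{a\}$. It remains to find the crossing root when $\la=\mu$ and $\xi_a=0$. In type C some $\xi_j$ is negative, and $2e_j$ is crossing. In type A, if $a=S+1$, then $a\notin I(\xi)$ gives a negative entry before $a$, and $\xi_S>0$. If $S\ge a$, then $\xi_S>0$ and $S>a$; there are only as many positions after $a$ as negative entries, so again a negative entry precedes $a$. In both cases a negative entry precedes a positive one, which gives a crossing root.

{\em Step 4: cells with $a\in I=I(\xi)$.} Here $x_\xi\in X_n$, and no root of $R(\xi)$ has an end in $I$. So $X_n$ meets the cell transversally, the normal spaces in the two ranks agree, and restriction respects the pole filtrations. The relative term is thus built from the relative versions of \eqref{cell}, with the same $\chi$ in both ranks. Note that $\mu+q\chi$ vanishes on $I$.

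Let $G_I$ be the classical group on the coordinates in $I$. It is $G_{z+1}$ in the larger rank and $G_z$ in the smaller. Let $B_I$ be its Borel subgroup, $V_I$ its natural module and $T'$ the torus on the other coordinates. Then
\[ TK=(T'\times B_I)\ltimes K', \]
where $K'$ involves the roots with at most one end in $I$ and is normalized by $G_I$. Filter the Hochschild complex of $K'$ as in \eqref{may}. The filtration is equivariant, compatible with restriction, and finite in each $T'$-weight.

The spaces $\mathfrak a^*$ and $\mathfrak b^*$ are sums of characters of $T'$, from the roots with no end in $I$, and of characters tensored with $V_I$ or $V_I^*$, from the other roots. So the relative term is built from shifts of the groups $\HH^*(Y_1(V_I)^*\otimes Y_2(V_I))$ for $G_z\subset G_{z+1}$, one for each summand of \eqref{may} whose $T'$-weight cancels $\mu+q\chi$. A monomial in such a summand is a configuration for $(\mu,\xi,I)$. The shift is its degree $D$, and the widths of $Y_1$ and $Y_2$ add up to at most $e$. Proposition~\ref{poly} now gives (a).
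\end{proof}

\subsection{The degree of a configuration}

For $q>2$, set $\gamma=c(\F_q)/2$ and $\beta=1-\gamma$. The definition of $c$ gives
\begin{equation}\label{gamma}
\tfrac12\le\gamma<1,\qquad \beta r(p-1)\ge2\gamma,\qquad \beta(p-1)\ge2\gamma-1.
\end{equation}

\begin{prop}\label{count}
Consider a configuration for $(\mu,\xi,I)$ in rank $m$, with $\xi\in W\la$.
\begin{enumerate}
\item $D-\frac e2\ge|R(\xi)|+\|\la\|-\|\mu\|/q$.
\item If $I=I(\xi)$, then $D-e\ge2(m-|I|)-2\|\la\|-3\|\mu\|$.
\item If $I=I(\xi)$, $\la=\mu$ and $q>2$, then $D-\gamma e\ge2\gamma(m-|I|)+t$, where $t$ is the number of crossing roots in $R(\xi)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $i$ with $\xi_i=0$, let $z_i^\pm$ be 1 if some $\al\in R(\xi)$ has $\pm\al_i>0$, and 0 otherwise. Let $Z$ be the set of those $i$ with $z_i^++z_i^-\ge1$. Put $\eps_i=z_i^+-z_i^-$, and $\eps_i=0$ if $\xi_i\neq0$. Every root of $R(\xi)$ has an end in the support of $\xi$, so
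\begin{equation}\label{Zroots}
\#\{\al\in R(\xi)\text{ with an end in }Z\}\ge2|Z|-\|\eps\|\ge|Z|.
\end{equation}

Let $\al$ be a positive root with $\ip\xi\al\le0$. Then $\ip{\sgn\xi}\al\le0$, and we claim that $\ip\eps\al\ge0$. If exactly one end of $\al$ is a zero of $\xi$, then $\al\in R(\xi)$ and the claim holds by definition. Suppose both ends are zeros. We have $z_i^-=1$ exactly when a negative entry precedes $i$. We have $z_i^+=1$ exactly when a positive entry follows $i$ or, in types C and D, when $\xi$ has a negative entry. So $\eps$ is weakly decreasing on the zeros of $\xi$, and nonnegative in types C and D, which proves the claim. Pairing \eqref{nu} with $\sgn\xi$ and with $\eps$ now gives
\begin{equation}\label{norms}
\sum_{i\notin I}|\nu_i|\ge\|\la\|,\qquad-\sum_{i\in Z}\eps_i\nu_i\ge\|\eps\|.
\end{equation}

(1) A low generator of degree $g$ has $p^j\le qg/2$. Assign $g/2$ to each end of each generator. The ends in $I$ receive at least $e/2$. By \eqref{balance}, each $i\notin I$ receives at least $|\nu_i|-|\mu_i|/q$. Now sum and use \eqref{norms}.

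(2) Pair \eqref{balance} with $\eps$. A positive root with $\ip\eps\al<0$ joins $Z$ to the support of $\xi$, so it has $\ip\eps\al=-1$ and no end in $I$. By \eqref{norms}, at least $\|\eps\|-\|\mu\|$ low generators have such a root. With \eqref{Zroots} this gives $D-e\ge2|Z|-\|\mu\|$. Finally, $m-|I|\le|Z|+\|\la\|+\|\mu\|$.

(3) Suppose $\xi_i=0$. Since $\mu$ is the dominant weight in $W\xi$, the above description of $z_i^\pm$ shows that $z_i^+=0$ implies $\mu_i\le0$, and $z_i^-=0$ implies $\mu_i\ge0$. Hence
\begin{equation}\label{signs}
m-|I|=\ell(\mu)+|Z|\qquad\text{and}\qquad\eps_i\mu_i\ge0.
\end{equation}

Call an end $i$ of a generator {\em heavy} if $i\in I$ or $\al_i\mu_i<0$. As $\ip\mu\al\ge0$, a generator has at most one heavy end. We distribute degrees as follows:
\begin{itemize}
\item a low generator with $j<r$ gives $\gamma$ to a heavy end and $\beta$ to any other end;
\item a low generator with $j=r$, which has degree 2, gives 1 to each end;
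\item a high generator gives $\gamma$ to its end in $I$, if it has one.
\end{itemize}
No generator gives more than its degree. Let $C_i$ be the amount received at $i$. Let $h$ be $|R(\xi)|$ plus the number of high generators with no end in $I$. Then $D-\gamma e\ge h+\sum_{i\notin I}C_i$.

Apply Lemma~\ref{vertex} to the equation \eqref{balance}, multiplied by $-1$ if $\mu_i<0$. This gives
\[ C_i\ge\beta(|\nu_i|-|\mu_i|)+[\mu_i\ne0]+(2\gamma-1)f_i, \]
where the bracket is 1 if the condition holds and 0 otherwise, $f_i=1$ if $\mu_i\nu_i>0$, and $f_i=|\nu_i|$ otherwise. Summing and using \eqref{norms}, we get
\begin{equation}\label{sum}
D-\gamma e\ge\ell(\mu)+h+(2\gamma-1)\sum_{i\notin I}f_i.
\end{equation}
We exhibit three disjoint contributions to the last two terms.

First, $f_i\ge-\eps_i\nu_i$ by \eqref{signs}, so $\sum_{i\in Z}f_i\ge\|\eps\|$ by \eqref{norms}. Together with the roots in \eqref{Zroots}, this contributes at least $2|Z|-(2-2\gamma)\|\eps\|\ge2\gamma|Z|$.

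Second, suppose $\xi_i\neq0$. If $\nu_i\neq0$ then $f_i\ge1$. If $\nu_i=0$, some root occurring in \eqref{nu} has $\al_i\xi_i>0$. As $\ip\xi\al\le0$, its other end $i'$ has $\al_{i'}\xi_{i'}<0$. So this root determines $i$, is counted in $h$, has no end in $Z$ and is not crossing. Each of the $\ell(\mu)$ such positions $i$ thus contributes at least $2\gamma-1$.

Third, the crossing roots contribute $t$. In total, the right hand side of \eqref{sum} is at least $2\gamma(\ell(\mu)+|Z|)+t$, and \eqref{signs} finishes the proof.
\end{proof}

\section{Homological stability}\label{sec:stab}

We first prove stability at the characteristic, and then treat the other primes and large values of $r$.

\begin{thm}\label{main}
Let $q=p^r$ and $n\ge0$.
\begin{enumerate}
\item If $q>2$, then $H_d(G_{n+1}(\F_q),G_n(\F_q);\F_p)=0$ for $d<c(\F_q)(n+\frac\delta2)$.
\item $H_d(\UU_{n+1}(q),\UU_n(q);\F_p)=0$ for $d<(1-\frac1q)(n+1)$.
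\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{lang}, it is enough to show that $\HH^d$ vanishes in the given range on each piece of Lemma~\ref{filt}.

(1) Suppose $\HH^d(E(\la,\la))\neq0$ for a piece of the first kind. We combine Propositions~\ref{cousin}(2) and~\ref{count}(3). In case (a),
\[ d\ge D+\gamma(2z+\delta-e)\ge2\gamma(n-z)+\gamma(2z+\delta)=\gamma(2n+\delta). \]
In case (b), $d\ge\gamma(2n+2)$. In case (c) we have $t\ge\delta-1$, so $d\ge2\gamma n+\delta$. For pieces of the second and third kinds, $\la$ has no zero coordinate, so every $I(\xi)$ is empty. Propositions~\ref{cousin}(1) and~\ref{count}(3) then give $d\ge\gamma(2n+2)$ and $d\ge2\gamma n+1$ respectively, and the third kind only occurs when $\delta=1$.

(2) The center acts on $E(\mu,\mu^*)$ with weight $(q+1)\sum\mu_i$, so we may assume $\sum\mu_i=0$. Then $\mu$ and each $\xi\in W\mu^*$ have at most $\|\mu\|/2$ entries of either sign. We claim that
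\[ m-|I(\xi)|\le\|\mu\|+|Z|\le\|\mu\|+|R(\xi)|. \]
If a negative entry of $\xi$ precedes a positive one, every zero of $\xi$ lies in $Z$ and the claim is clear. Otherwise the complement of $I(\xi)$ is the union of an initial and a final segment. The first has length at most $\|\mu\|/2+\sum z_i^+$ and the second at most $\|\mu\|/2+\sum z^-_i$, and the two sums add up to $|Z|$.

Proposition~\ref{count}(1) now gives $D-\frac e2\ge(1-\frac1q)(m-|I|)$ for $I=I(\xi)$. In case (a) we get $d\ge(1-\frac1q)(n-z)+z+1$. In case (c) we get $d\ge(1-\frac1q)n+1$. In case (b), and for pieces of the second kind, we get $d\ge(1-\frac1q)(n+1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}

Away from the characteristic the homology is known \cite{Qui,FP}. The range we need follows quickly from the \'etale method of Quillen and Friedlander \cite{Fri}.

\begin{lem}\label{away}
For a prime $\ell\ne p$, the relative $\F_\ell$-homology of each inclusion in Theorem~\ref{A}, with $\SO$ in place of $\OO$, vanishes for $d<2n$.
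\end{lem}

\begin{proof}
Write the inclusion as $G^F\subset G'^F$. The homogeneous space $G'(\mathbb C)/G(\mathbb C)$ is homotopy equivalent to a sphere or a Stiefel manifold, and is $(2n-1)$-connected. The \'etale $\F_\ell$-cohomology of these groups over $k$ agrees naturally with that of the complex groups \cite{FrP}. By the K\"unneth theorem, the relative cohomology of $G^i\subset G'^i$ thus vanishes below degree $2n$ for all $i$. Now use the natural spectral sequence
\[ H^j_{\text{\'et}}(G^i\times G/G^F;\F_\ell)\Longrightarrow H^{i+j}(G^F;\F_\ell) \]
and the Lang isomorphism $G/G^F\cong G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We must show that the relative homology vanishes for $d\le cn$, and may assume $n\ge1$. By finite generation, it suffices to do so modulo each prime. By the relative Hochschild--Serre spectral sequence, we may replace $\OO$ by its index 2 subgroup $\SO$. Lemma~\ref{away} handles the primes $\ell\ne p$, and Theorem~\ref{main}(1) handles the prime $p$ in the non-unitary cases.

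For $\UU_{n,n}(\F_{q^2})=\UU_{2n}(q)$, two applications of Theorem~\ref{main}(2) give vanishing for $d\le2(1-\frac1q)n$. If $q=p$, this slope equals $c(\F_{q^2})$. Otherwise $c(\F_{q^2})\le\frac{2p}{p+1}\le2(1-\frac1q)$.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}

As above, we only need to consider the prime $p$, with $\SO$ in place of $\OO$. The unitary case follows from Theorem~\ref{main}(2), since $p^{r/2}\ge1+\frac r{10}$.

In the other cases, $G(\F_q)$ is the group of fixed points of $(g_j)\mapsto(\operatorname{Fr}g_{j-1})$ on $G^r$, where $j\in\Z/r$ and $\operatorname{Fr}$ is the $p$th power Frobenius map. By \eqref{lang}, we must show that $\HH^d(k[G]^{\otimes r})=0$. Here relative cohomology is taken for $G_n^r\subset G_{n+1}^r$, acting on the $j$th factor through $(g_j,\operatorname{Fr}g_{j-1})$.

Let $b=\lfloor2d/r\rfloor$. The hypothesis on $d$ gives $b<n$ and $d+r\le2n-5b$. Let $O\subset k[G]$ be the part of the $\ell^1$ height filtration with $\|\la\|\le b$. The complex $(O\to k[G])^{\otimes r}$ resolves $(k[G]/O)^{\otimes r}$. Its terms $M_J$ are indexed by the subsets $J\subset\Z/r$, and have $O$ in the factors $j\in J$. It suffices to show that
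\[ \HH^d((k[G]/O)^{\otimes r})=0\qquad\text{and}\qquad\HH^{d+|J|-1}(M_J)=0\ \text{ for }J\neq\emptyset. \]

In each rank, $(k[G]/O)^{\otimes r}$ is built from external tensor products of the modules $\nabla(\la_j)\otimes\nabla(-\la_{j+1})^{(1)}$, with all $\|\la_j\|>b$. Apply Propositions~\ref{cousin}(1) and~\ref{count}(1) with $p$ in place of $q$. They show that the cohomology lies in degrees at least
\[ \sum_j\big(\|\la_{j+1}\|-\|\la_j\|/p\big)\ge r(b+1)/2>d. \]

For $M_J$, Shapiro's lemma removes the factors $j\notin J$ by setting $g_j=\operatorname{Fr}g_{j-1}$. What remains is a pair for $G^J$. It is built from external tensor products of pairs $\nabla(\mu)\otimes\nabla(-\la)^{(r')}$ with $\|\mu\|,\|\la\|\le b$ and $r'\ge1$. By Propositions~\ref{cousin}(2) and~\ref{count}(2), each of these has $\HH^i=0$ for $i\le2n-5b$. By the K\"unneth theorem the same holds for $M_J$, and $d+|J|-1\le2n-5b$. \qed

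\section{Unstable classes}\label{sec:opt}

In this section we find a class on the boundary of the range of Theorem~\ref{main}(1) in one piece of the filtration, and show that it survives. Let $q=p$ be odd. Set $\eta=2$ in type A and $\eta=1$ in type C, and define $n$ and $d$ by
\[ 2n+2=\eta(p+1)s,\qquad d=\eta(p-1)s=c(n+1). \]
Note that $\eta s\le n$. For $0\le i\le s$, let
\[
\begin{array}{lll}
\omega_i=(1^i,0,\dots,0,(-1)^i),& L_i=\Lambda^iV\otimes\Lambda^iV^*&\text{in type A},\\
\omega_i=(1^i,0,\dots,0),& L_i=\Lambda^iV&\text{in type C},
\end{array}
\]
where exponents denote repetition. Write $E_{i,j}=E(\omega_i,\omega_j)$.

\begin{lem}\label{extremal}
For $i,j\le s$, we have $\HH^b(E_{i,j})=0$ for $b<2n+2-\eta(i+j)$. Moreover $\HH^d(E_{s,s})\cong k$.
\end{lem}

\begin{proof}
In both ranks, $L_i$ has a good filtration with one factor $\nabla(\omega_{i'})$ for each $i'\ge0$ such that $\eta i'=\eta i-2u$ with $u\ge0$ (see \cite[4.9]{AJ}, \cite[II.4.21]{Jan}). The projection respects the height filtrations. It is nonzero on each factor: the product of a highest weight vector of $L_{i'}$ with the $u$th divided power of the invariant element of $\Lambda^2V$, or of $V\otimes V^*$, represents a nonzero element of that factor in both ranks.

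So the kernel of $L_i\otimes L_j^{(1)}\to E_{i,j}$ is built from pairs $E_{i',j'}$ with $\eta(i'+j')\le\eta(i+j)-2$. By induction on $i+j$, this map is an isomorphism on $\HH^b$ for $b\le2n+2-\eta(i+j)$. Proposition~\ref{poly} then gives the vanishing statement.

It remains to compute $\HH^d(L_s\otimes L_s^{(1)})$. The functor $Y=\Lambda^s\otimes\Lambda^{s(1)}$ has degree $N=(p+1)s$, which is the dimension of $V$ in rank $n+1$. In the proof of Proposition~\ref{poly}, only $\kappa=(1^N)$ therefore contributes. By the exponential property of exterior powers \cite[Thms 1.2 and 1.7]{FFSS},
\[ \Ext^*_{\GL_N}(Y,\Lambda^N)\cong\Ext^*_{\mathcal P}(\Lambda^s,\Lambda^s)\otimes\Ext^*_{\mathcal P}(\Lambda^{s(1)},\Lambda^{ps}), \]
where $\mathcal P$ is the category of strict polynomial functors. The first factor is $k$. By \cite[Thm 5.8]{FFSS}, the second is the $s$th divided power of a line in degree $p-1$, so it is a line in degree $(p-1)s$. This settles type C. By duality, $\Ext^*_{\GL_N}(\Lambda^N,Y)$ is also a line in that degree. In type A we thus get a single line, in degree $2(p-1)s$.
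\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Use the $\ell^\infty$ height filtration, and let $O\subset k[G]$ be its part up to the height of $\omega_s$. Its pieces are the $E(\la,\la)$ with $\la_i\in\{0,\pm1\}$ and $\ell(\la)\le\eta s$. In type A, those with $\sum\la_i\ne0$ have no cohomology, because the center acts nontrivially. The remaining pieces are the $E_{i,i}$ for $i\le s$.

By Lemma~\ref{extremal}, those with $i<s$ have $\HH^d=\HH^{d+1}=0$. So $\HH^d(O)\cong\HH^d(E_{s,s})\cong k$. The proof of Theorem~\ref{main} shows that $\HH^{d-1}$ vanishes on every piece of the filtration, hence on $k[G]/O$. Therefore $\HH^d(O)$ injects into
\[ \HH^d(k[G])=H^d(G_{n+1}(\F_p),G_n(\F_p);k). \]
This proves the non-vanishing. As $d=c(n+1)$ and $s$ is arbitrary, no larger slope can hold with $\F_p$ coefficients, nor, by universal coefficients, with $\Z$ coefficients.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
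If $d+1<c(n+1)$, then $H_d(G_n(\F_q);\F_p)$ is stable by Theorem~\ref{main}, so it vanishes for $d>0$. Now let $q=p\ge5$, and take $n$ and $d$ as at the start of this section. Since $c>1$, we have $d<c(n+2)-1$, so $H_d(G_{n+1}(\F_p);\F_p)=0$. The nonzero relative group of Theorem~\ref{B} therefore injects into $H_{d-1}(G_n(\F_p);\F_p)$.
\end{proof}

\appendix

\section{An inequality for $p$-adic expansions}

We prove here the estimate used at each coordinate in Proposition~\ref{count}(3). Bounding cohomological degrees through the $p$-adic expansion of a weight goes back to Quillen \cite{Qui}; see also \cite[Sec 2]{BNP2}. Let $\gamma$ and $\beta=1-\gamma$ satisfy \eqref{gamma}.

\begin{lem}\label{vertex}
Let $m_0$ and $u_j,v_j$, for $0\le j\le r$, be nonnegative integers with
\[ m_0+\sum_{j=0}^rp^j(u_j-v_j)=q\nu,\qquad\nu\in\Z. \]
Put $\gamma'=\gamma$ if $m_0>0$, and $\gamma'=\beta$ if $m_0=0$. Put $f(\nu)=1$ if $m_0\nu>0$, and $f(\nu)=|\nu|$ otherwise. Then
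\[ \sum_{j<r}(\beta u_j+\gamma'v_j)+u_r+v_r\ \ge\ \beta(|\nu|-m_0)+[m_0>0]+(2\gamma-1)f(\nu). \]
\end{lem}

\begin{proof}
Changing $\nu$ by 1 changes the right hand side by at most $\beta+2\gamma-1\le1$. So we may assume $u_r=v_r=0$. Define $m_{j+1}=(m_j+u_j-v_j)/p$. These are integers, and $m_r=\nu$. Let
\[ g_j=\beta u_j+\gamma'v_j-\beta(|m_{j+1}|-|m_j|). \]
We must show that $\sum_{j<r}g_j\ge[m_0>0]+(2\gamma-1)f(\nu)$.

Since $u_j+v_j\ge p|m_{j+1}|-|m_j|$ and $\gamma'\ge\beta$, we always have $g_j\ge\beta(p-1)|m_{j+1}|$. If $m_0>0$ and $m_j>0\ge m_{j+1}$, then $v_j\ge m_j+p|m_{j+1}|$, and we get the better bound
\[ g_j\ge m_j+(\gamma p-\beta)|m_{j+1}|\ge1+\beta(p-1)|m_{j+1}|. \]
If all of $m_0,\dots,m_r$ are positive, then $f(\nu)=1$ and $\sum g_j\ge\beta r(p-1)\ge2\gamma$, as required. Otherwise either $m_0=0$ or the better bound applies for some $j$. Then
\[ \sum_{j<r} g_j\ge[m_0>0]+\beta(p-1)|\nu|\ge[m_0>0]+(2\gamma-1)f(\nu).\qedhere \]
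\end{proof}

\begin{thebibliography}{99}
\bibitem{AJ} H.~H. Andersen and J.~C. Jantzen, Cohomology of induced representations for algebraic groups, {\em Math. Ann.} 269 (1984).
\bibitem{BNP1} C.~Bendel, D.~Nakano and C.~Pillen, On the vanishing ranges for the cohomology of finite groups of Lie type, {\em Int. Math. Res. Not.} (2012), arXiv:0906.0026.
\bibitem{BNP2} C.~Bendel, D.~Nakano and C.~Pillen, Extensions for finite Chevalley groups III: rational and generic cohomology, arXiv:1306.3385.
\bibitem{Bof} G.~Boffi, On some plethysms, {\em Adv. Math.} 89 (1991).
\bibitem{FP} Z.~Fiedorowicz and S.~Priddy, {\em Homology of classical groups over finite fields and their associated infinite loop spaces}, Lecture Notes in Math. 674, Springer, 1978.
\bibitem{FFSS} V.~Franjou, E.~Friedlander, A.~Scorichenko and A.~Suslin, General linear and functor cohomology over finite fields, {\em Ann. of Math.} 150 (1999).
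\bibitem{Fri} E.~Friedlander, Computations of $K$-theories of finite fields, {\em Topology} 15 (1976).
\bibitem{FrP} E.~Friedlander and B.~Parshall, \'Etale cohomology of reductive groups, in Lecture Notes in Math. 854, Springer, 1981.
\bibitem{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams, $E_\infty$-cells and general linear groups of finite fields, arXiv:1810.11931.
\bibitem{Jan} J.~C. Jantzen, {\em Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem{Kem} G.~Kempf, The Grothendieck--Cousin complex of an induced representation, {\em Adv. Math.} 29 (1978).
\bibitem{LS} A.~Lahtinen and D.~Sprehn, Modular characteristic classes for representations over finite fields, {\em Adv. Math.} 323 (2018).
\bibitem{Qui} D.~Quillen, On the cohomology and $K$-theory of the general linear groups over a finite field, {\em Ann. of Math.} 96 (1972).
\bibitem{Sch} M.~Schlichting, On the homology stability range for symplectic groups, arXiv:2205.08021.
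\bibitem{SiW} I.~Sierra and N.~Wahl, Homological stability for symplectic groups via algebraic arc complexes, arXiv:2411.07895.
\bibitem{Spr} D.~Sprehn, Nonvanishing cohomology classes on finite groups of Lie type with Coxeter number at most $p$, arXiv:1407.3299.
\bibitem{SW} D.~Sprehn and N.~Wahl, Homological stability for classical groups, arXiv:1812.08742.
\bibitem{Tou} A.~Touz\'e, Cohomology of classical algebraic groups from the functorial viewpoint, {\em Adv. Math.} 225 (2010).
\bibitem{Wang} K.~Wang, Periodic families in the homology of $\GL_n(\F_2)$, arXiv:2601.12431.
\end{thebibliography}

\end{document}
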